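\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{{\mathbb R}}
\newcommand{\eps}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\se}{{\mathsf e}}
\newcommand{\fw}{{\mathfrak w}}
\newcommand{\bq}{{\mathbf q}}
\newcommand{\bx}{{\mathbf x}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Incompressible Mooney--Rivlin Elastodynamics]{Finite Time Blow-up for\\ Incompressible Mooney--Rivlin Elastodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that smooth motions of a 3-D incompressible Mooney--Rivlin solid can break down in finite time, although its plane waves are linear at every amplitude. For every such material other than the Hookean one, we construct a solution in a ring with clamped boundary, with no external force and with arbitrarily small energy, whose velocity and deformation gradient grow like $1/(T-t)$ on an interior circle. The singularity comes from the dependence of the wave speed on the displacement, as in the Hunter--Saxton equation. The main difficulty is the nonlocal pressure. We construct a singular wave whose pressure is determined from one side, adjust it to the boundary condition by infinitely many thin layers, and remove the remaining error by an energy estimate with a singular divergence-free multiplier.
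\end{abstract}

\maketitle

\section{Introduction}

This paper concerns large motions of incompressible isotropic elastic bodies. Their equations satisfy a null condition at the undeformed state, and for this reason small disturbances in free space survive for a long time. For Mooney--Rivlin materials, the classical model of rubber, the degeneracy is complete: on every homogeneous deformation, plane waves of every amplitude obey linear equations \cite{BH}. It is natural to ask whether such a complete degeneracy prevents singularities. We prove that it does not. A clamped Mooney--Rivlin ring, left to itself, can develop infinite strain at interior points in finite time from smooth initial data.

The small data theory is well developed. In 3-D, global existence was proved in \cite{Ebin} for Hookean materials and in \cite{ST05,ST07} for general isotropic ones, including those considered here. In 2-D, almost global existence was obtained by Lei, Sideris, and Zhou \cite{LSZ}, who treated the pressure as a nonlocal null form. Global existence in the 2-D Hookean case followed in \cite{Lei,Wang}. For bounded bodies with clamped boundary, local existence for data of any size is due to Hrusa and Renardy \cite{HR}.

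The classical breakdown results for elastic waves \cite{John74,John84} rest on genuine nonlinearity, which makes plane waves steepen into shocks. This mechanism is absent for Mooney--Rivlin materials. Singularities of the unforced incompressible Euler equations have recently been constructed by successive amplification of oscillatory layers; see \cite{ABC}, and \cite{Zheng} for an account of the construction by OpenAI. In a solid such layers are subject to an elastic restoring force, and we shall not use this mechanism either. To our knowledge, our solutions are the first in the literature to break down from smooth finite energy data, without forcing, in a 3-D incompressible material which is linearly degenerate at every state.

Our starting point is a simple observation. In an axisymmetric motion, the speed of shear waves polarized in the meridian plane depends on the hoop stretch $r/R$. A wave which moves particles radially therefore changes its own speed through its \emph{displacement}, an effect which plane waves cannot detect. This is the structure of the variational wave equation $u_{tt}=c(u)(c(u)u_x)_x$, whose singularities were found by Hunter and Saxton \cite{HS} and by Glassey, Hunter, and Zheng \cite{GHZ}. As in \cite{BZ}, and in the geometric theory of shock formation \cite{Alinhac,Christodoulou}, we unfold the singularity by characteristic coordinates.

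The pressure makes it hard to turn this observation into a proof. It couples the singular wave instantaneously to the rest of the body, and since the strain is unbounded, the coupling is not perturbative. We proceed in three steps. First, we construct an exact singular wave in a thin layer under the surface. We integrate the pressure outward from the interior, which is at rest, using majorant norms in the style of \cite{Lax,Wagschal} (Sections \ref{majorant}, \ref{wave}). Second, we restore the boundary condition by adding waves in a sequence of shrinking boundary layers. These waves exert no pressure on the interior, and they leave an error of size $\exp(-(T-t)^{-0.9})$ (Sections \ref{layer1}, \ref{layer2}). Third, we show that perturbations of the singular wave grow by at most $\exp(C(T-t)^{-3/4})$ (Sections \ref{weight}, \ref{higher}). The multiplier for this estimate is a Lie derivative of the flux form, so it is divergence-free and eliminates the pressure. Since $3/4<0.9$, the error can be removed by solving backward from the singular time, as in \cite{Merle} (Section \ref{proof}).

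We close with the limitations of the result. The singularity lies in the interior, but the second step uses the boundary, and we do not prove blow-up for the Cauchy problem in $\rr^3$. The mechanism disappears for the exactly Hookean material, which we do not treat. The data are small in energy but have large strain, and we make no claim of stability.

\section{Preliminaries and Main Results}\label{results}

Let $x(t,X)$ be the position of the material point $X\in\Omega\subset\rr^3$, and let $F=\nabla x$. The Mooney--Rivlin strain energy is
\[
W(F)=\tfrac12c_1|F|^2+\tfrac12c_2|\cof F|^2,\qquad c_1,c_2>0.
\]
The limiting case $c_2=0$ is the Hookean material. Both $F$ and $\cof F$ are affine along rank-one lines. Hence $W$ is a strictly convex quadratic polynomial on each such line, which gives strong ellipticity and the linearity of plane waves. The motion of a clamped body is governed by
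\begin{equation}\label{Elas}
\begin{cases}
x_{tt}-\nabla\cdot\dfrac{\pa W}{\pa F}(F)+F^{-\top}\nabla p=0,\qquad \det F=1&\text{in }\Omega,\\[2mm]
x=X&\text{on }\pa\Omega.
\end{cases}
\end{equation}
By a \emph{ring} we mean the solid obtained by rotating about the $Z$-axis a bounded, simply connected domain $\Sigma$ in the $(R,Z)$-plane, with real analytic boundary and $\overline\Sigma\subset\{R>0\}$. A round solid torus is an example.

\begin{thm}\label{thm}
Let $c_1,c_2>0$, let $\Omega$ be a ring, and let $\delta_*>0$. There exist $T>0$, a circle $\Gamma\subset\Omega$, and a solution $(x,p)\in C^\infty([0,T)\times\overline\Omega)$ of \eqref{Elas} such that, for $0\le t<T$, the map $x(t,\cdot)$ is a diffeomorphism of $\overline\Omega$,
\[
\|x_t(t)\|_{L^2}+\|F(t)-I\|_{L^2}\le\delta_*,
\]
and
\[
\|x_t(t)\|_{L^\infty}\sim\|F(t)\|_{L^\infty}\sim\frac1{T-t}.
\]
The solution extends continuously to $t=T$, and smoothly away from $\Gamma$.
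\end{thm}

We shall use the local theory in the following form.

\begin{lem}\label{local}
Add to \eqref{Elas} a body force which is a smooth function of $(t,X)$. A solution which is smooth on $[t',t'']\times\overline\Omega$ continues uniquely, as a smooth solution, for a short time past $t''$.
\end{lem}

This is the existence and uniqueness theorem of \cite{HR} for strongly elliptic incompressible materials. The compatibility conditions hold because the data come from a smooth solution. The solution in \cite{HR} has finite Sobolev regularity, and smoothness propagates in the usual way, by difference quotients in $t$ and Stokes regularity; the computation is that of Section \ref{higher}. By uniqueness, symmetries are preserved.

Rescale time so that $c_1+c_2=1$. We consider axisymmetric motions without swirl. From now on $X=(R,Z)\in\Sigma$, $x=(r,z)$, $\nabla=(\pa_R,\pa_Z)$, and $dX=R\,dR\,dZ$. For such motions $W=\frac12c^2|\nabla x|^2+\Pi$, where
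\[
c^2=c_1+c_2\frac{r^2}{R^2},\qquad \Pi=\frac{c_1r^2}{2R^2}+\frac{c_2R^2}{2r^2}.
\]
The equations in \eqref{Elas} become
\begin{equation}\label{axi}
\cM(x)+\nabla_xp=0,\qquad r\det\nabla x=R,
\end{equation}
with $\nabla_x=(\nabla x)^{-\top}\nabla$, $e_r=(1,0)$, and
\[
\cM(x)=x_{tt}-\Delta_cx+\big(cc_r|\nabla x|^2+\Pi_r\big)e_r,\qquad \Delta_c=R^{-1}\nabla\cdot(Rc^2\nabla\,).
\]
Set $\dv_xv=r^{-1}\nabla_x\cdot(rv)$. This is the negative adjoint of $\nabla_x$ in $L^2(dX)$.

Near $\pa\Sigma$ we use analytic coordinates $X=X(\sigma,m)$, with $\sigma$ periodic, such that $dX=d\sigma\,dm$, the boundary is $\{m=0\}$, and $X_m$ is the inner unit normal there. To obtain them, take $d\sigma$ to be $R$ times arclength on $\pa\Sigma$, keep $\sigma$ constant on normal lines, and define $m$ by integrating the density along these lines. The coordinates of the current position are denoted by $(\varsigma,\nu)$, so that $x=X(\varsigma,\nu)$.

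The equations are reversible. \emph{We shall place the singularity at $t=0$ and construct the solution for small $t>0$.} We write $D=(\pa_t,\pa_\sigma)$, and repeated indices $a,a'$ are summed over $t,\sigma$.

\section{Majorant Norms}\label{majorant}

The following algebra will be used for two Goursat problems. Let
\[
\Theta(z)=\frac1{16}\sum_{n\ge0}\frac{z^n}{(n+1)^2}.
\]
Coefficient by coefficient, $\Theta^2\le\Theta$ and $\Theta\le4\Theta'$. Thus the same inequalities hold for all derivatives on $[0,1)$, and there
\begin{equation}\label{theta}
\frac{n!}{16(n+1)^2}\le\Theta^{(n)}(z)\le\frac{n!}{(1-z)^{n+1}}.
\end{equation}
Consider formal series $f=\sum f_k(\sigma,\xi)t^k/k!$ with smooth coefficients, periodic in $\sigma$, where $\xi_-\le\xi\le\xi_+$. Given $\theta,\rho,\lambda>0$ and $d>\max(\lambda,\xi_+-\xi_-)$, define
\[
\|f\|=\sup_{i,k,l,\sigma,\xi}\frac{|\pa_\sigma^i\pa_\xi^lf_k(\sigma,\xi)|\,\theta^k\rho^i\lambda^l}{\omega_{kl}(\xi)\,\Theta^{(i+k+l)}((\xi_+-\xi)/d)}.
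\]
We use two choices of weight:
\begin{itemize}
\item[(a)] $\omega_{kl}=l!$ for $\xi\ge\xi_0$ and $\omega_{kl}=1$ for $\xi<\xi_0$, for a fixed $\xi_0$;
\item[(b)] $\omega_{kl}=((k+l)!)^{s-1}$, for a fixed $s>1$.
\end{itemize}
Let $\cJ f=\int_0^tf\,dt$ and $If=\int_{\xi_+}^\xi f\,d\xi$.

\begin{lem}\label{algebra}
In both cases $\|fg\|\le\|f\|\|g\|$, and
\[
\|\cJ\|\le4\theta,\quad \|\pa_\sigma\cJ\|\le\theta/\rho,\quad \|I\|\le4d,\quad\|\pa_\sigma I\|\le d/\rho.
\]
Moreover, $\|\pa_tI\|\le d/\theta$ in case {\rm(a)}, and $\|\pa_\xi\cJ\|\le\theta/\lambda$ in case {\rm(b)}.
\end{lem}

\begin{proof}
We have $\omega_{kl}\omega_{k'l'}\le\omega_{k+k',l+l'}$. The product estimate follows from the Leibniz rule and
\[
\sum_j\binom nj\Theta^{(j)}\Theta^{(n-j)}=(\Theta^2)^{(n)}\le\Theta^{(n)}.
\]
The operator $\cJ$ shifts $k$ by one, and $I$ shifts $l$ by one when $l\ge1$. For these terms the bounds follow from the definition and $\Theta^{(n)}\le4\Theta^{(n+1)}$. When $l=0$, use that $\int_\xi^{\xi_+}\Theta^{(n)}d\xi'$ is at most $d\,\Theta^{(n)}$, and at most $d\,\Theta^{(n-1)}$ if $n\ge1$, both evaluated at $(\xi_+-\xi)/d$.
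\end{proof}

Consequently, a power series whose coefficients of degree $n$ have norm at most $AB^n$ defines a map with Lipschitz constant $\lesssim AB$ on a ball of radius $\sim B^{-1}$. In case (a), a series of finite norm converges for small $|t|$ to a smooth function, which is analytic in all variables for $\xi<\xi_0$.

\section{The Singular Shear Wave}\label{wave}

We first write \eqref{axi} in characteristic coordinates. Let $g$ be the Euclidean inner product on covectors of $\Sigma$, and put $G=\pa_t\otimes\pa_t-c^2g$. In the coordinates $(t,\sigma,m)$ we have $\pa_t^2-\Delta_c=\pa_\alpha G^{\alpha\beta}\pa_\beta$. Replace $m$ by a new variable $u$, writing $m=m(t,\sigma,u)$, and set
\[
\mu=m_u,\quad \varpi=dm-m_a\,d\xi^a,\quad L^a=G(d\xi^a,\varpi),\quad \kappa=cc_r\,g(\varpi,\varpi),
\]
where $\xi^a=t,\sigma$. Let $L=L^a\pa_a$. Since $c_2>0$, we have $\kappa>0$. We impose the eikonal equation
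\begin{equation}\label{eik}
G(\varpi,\varpi)=0,\qquad L^t=-m_t>0.
\end{equation}
As $\varpi=\mu\,du$, the wave operator takes the form
\begin{equation}\label{box}
\mu(\pa_t^2-\Delta_c)y=\pa_a\big(\mu G^{aa'}y_{a'}+L^ay_u\big)+\pa_u(Ly),
\end{equation}
where on the right, and for the rest of this section, derivatives are taken in the variables $(t,\sigma,u)$. Differentiating \eqref{eik} in $u$ gives
\begin{equation}\label{Lmu}
L\mu=-\kappa r_u+\tfrac12\mu\,(\pa_mG)(\varpi,\varpi),
\end{equation}
with $\pa_mG$ computed at fixed $r$.

We look for a solution with
\begin{equation}\label{ansatz}
m_u=\psi^2,\qquad x_u=\psi b\,x_\sigma+\psi^2N,\qquad N=X_m(\varsigma,\nu)/\varsigma_\sigma .
\end{equation}
Then $\varsigma_\sigma\nu_u-\varsigma_u\nu_\sigma=\mu$, which is the incompressibility constraint. Also
\begin{equation}\label{frame}
x_\sigma\cdot\nabla_x=\pa_\sigma,\qquad N\cdot\nabla_x=\psi^{-2}(\pa_u-\psi b\,\pa_\sigma).
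\end{equation}
Let $[\psi]$ denote $\psi$ times any function which is polynomial in $b$, $\psi$, $b_\sigma$, $D\psi$, and analytic in $\sigma$ and $D^{\le2}(x,m)$. Equation \eqref{Lmu} follows from
\begin{equation}\label{Lpsi}
2L\psi=-\kappa b\,r_\sigma+[\psi],
\end{equation}
where the last term contains no derivative of $b$ or $\psi$.

Next, multiply the momentum equation by $\mu$ and use \eqref{box}. The quantities $x_u$, $\mu$, $D\mu$, and $\pa_uL^a$ are all $[\psi]$. Furthermore,
\[
Lx_u=(bL\psi+\psi Lb)x_\sigma+[\psi],\qquad \mu\,cc_r|\nabla x|^2=\kappa b^2|x_\sigma|^2+[\psi].
\]
Together with \eqref{Lpsi}, this gives
\begin{equation}\label{mom}
2\psi(Lb)\,x_\sigma+\kappa b^2\big(|x_\sigma|^2e_r-r_\sigma x_\sigma\big)+\psi^2\nabla_xp=[\psi].
\end{equation}
The middle term equals $\kappa b^2z_\sigma(z_\sigma,-r_\sigma)$, and so it is orthogonal to $x_\sigma$. This is the key cancellation. It allows us to divide the $x_\sigma$-component of \eqref{mom} by $\psi$ and solve for $b_t$. By \eqref{frame}, the $N$-component determines $p_u$, and
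\begin{equation}\label{pu}
|p_u|\lesssim|z_\sigma|+|\psi|.
\end{equation}
With $\bq=(b,\psi)$ and $\bx=(x,m)$, we arrive at a system
\begin{equation}\label{goursat}
\bq_t=\Phi_1,\qquad p_u=\Phi_2,\qquad \bx_u=\Psi(\bq,x,x_\sigma),
\end{equation}
in which $\Phi_1,\Phi_2$ are analytic functions of $(\sigma,\bq,\bq_\sigma,D^{\le2}\bx,p_\sigma)$. It has no singularity at $\psi=0$. Conversely, if a solution of \eqref{goursat} satisfies \eqref{eik} for one value of $u$, then by \eqref{Lmu} it does so for all $u$, and it solves \eqref{axi} wherever $\psi\ne0$.

\begin{lem}\label{core}
For small $\eps>0$ there exist $\sigma_0$ and a smooth solution of \eqref{eik}, \eqref{goursat}, defined for small $|t|$ and $-4\eps\le u\le0$, with the following properties.
\begin{enumerate}
\item[(i)] Near $u=0$ it is the rest state $x=X(\sigma,m)$, $p=0$.
\item[(ii)] For small $t\ge0$, we have $\psi>0$ except at $P=(0,\sigma_0,-\eps)$. Near $P$, for $t\ge0$,
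\[
b\ne0,\qquad\psi\sim t+|\sigma-\sigma_0|^4+|u+\eps|^4,\qquad |p_u|\lesssim\psi^{1/4}.
\]
Moreover, $m(P)\ge2\eps$.
\item[(iii)] The functions $b$ and $D^{\le1}(x-X(\sigma,m))$ are $O(\eps^{100})$. As a function of $(t,\sigma,m)$, the displacement $x-X$ is holomorphic and $O(\eps^{100})$ for $|t|,|m|\le c_*\eps$ and $|\mathrm{Im}\,\sigma|\le2\rho_*$.
\end{enumerate}
The constants in {\rm(iii)}, including $c_*,\rho_*\in(0,1)$, are independent of $\eps$.
\end{lem}

\begin{proof}
Let $\ell_0$ be the period of $\sigma$, and put
\[
\psi_0=\sin^4\big(\pi(\sigma-\sigma_0)/\ell_0\big)+(1+u/\eps)^4.
\]
We first describe the rest state in characteristic coordinates. Solve \eqref{eik}, with $c=1$ and initial value $m=10\eps+\int_0^u\psi_0^2\,du$, by the Cauchy--Kovalevskaya theorem. Put $x=X(\sigma,m)$ and $b=p=0$, and solve the linear equation \eqref{Lpsi} with initial value $\psi_0$. Then $\psi^2=m_u$, since both solve \eqref{Lmu}. This gives a solution of \eqref{goursat}, to be marked by a superscript $0$. It is analytic in $(t,\sigma,u/\eps)$, uniformly in $\eps$ and $\sigma_0$.

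Let $\chi$ be of Gevrey class $2$, with compact support in $(-2,0)$ and $\chi(-1)=\pm1$. We solve
\begin{align*}
\bq-\bq^0&=\big(\eps^{100}\chi(u/\eps),0\big)+\cJ(\Phi_1-\Phi_1^0),\\
\bx-\bx^0&=I(\Psi-\Psi^0),\qquad p=I(\Phi_2-\Phi_2^0).
\end{align*}
Use case (a) of Section \ref{majorant}, with $\xi=u$, $\xi_+=0$, $\xi_0=-2\eps$, and $d=8\eps$. Take $\rho$ and $\lambda/\eps$ small and fixed, and measure the unknown by
\[
\|\pa_\sigma^{\le1}(\bq-\bq^0)\|+\theta\|\pa_t(\bq-\bq^0)\|+\|D^{\le2}(\bx-\bx^0)\|+\|\pa_\sigma^{\le1}p\|.
\]
On a small ball, $\Phi_1$ and $\Phi_2$ have Lipschitz constants $O(1)$, and $D^{\le1}\Psi$ has Lipschitz constant $O(\theta^{-1})$. Write $D^2I=(DI)D$. By Lemma \ref{algebra}, the right-hand side above has Lipschitz constant $O(\theta+\eps\theta^{-2})$. Choose $\theta$ small, and then $\eps$ small. We obtain a fixed point of size $O(\eps^{100})$, depending continuously on $\sigma_0$. The iteration preserves vanishing near $u=0$, which gives (i), and hence \eqref{eik}.

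At $t=0$ we have $\psi=\psi_0$. Therefore $m\ge2\eps$ for $u\ge-2\eps$, while $m<-100\eps$ at $u=-4\eps$. Between these two values of $u$, the solution is analytic and $\psi_0\ge1$. The inverse function theorem in the variables $(t/\eps,\sigma,u/\eps)$ now gives (iii).

It remains to choose $\sigma_0$. Near a highest point of $\pa\Sigma$, the function $Z_\sigma(\sigma,0)$ changes sign and $R_\sigma(\sigma,0)\ne0$. Since $x_\sigma(P)=X_\sigma(\sigma_0,0)+O(\eps)$, the intermediate value theorem provides $\sigma_0$ with $z_\sigma(P)=0$ and $r_\sigma(P)\ne0$. The sign of $r_\sigma(P)$ is known beforehand, and we give $\chi(-1)$ the opposite sign. Then $\psi_t(P)>0$ by \eqref{Lpsi}, which gives the assertions about $\psi$. Finally,
\[
|z_\sigma|\lesssim t+|\sigma-\sigma_0|+|u+\eps|\lesssim\psi^{1/4},
\]
and \eqref{pu} completes the proof of (ii).
\end{proof}

Extended by the rest state, this is a solution of \eqref{axi} on all of $\Sigma$ for small $t>0$. Only the boundary condition fails.

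\section{Correction at the Boundary, I}\label{layer1}

Near $\pa\Sigma$ we describe incompressible motions by a generating function $S(t,\sigma,\nu)$:
\begin{equation}\label{gen}
\varsigma=\sigma+S_\nu,\qquad m=\nu+S_\sigma.
\end{equation}
The boundary condition holds if $S=S_\nu=0$ on $\nu=0$.

The wave of Lemma \ref{core} has such a generating function. Indeed, the form $(m-\nu)d\sigma+(\varsigma-\sigma)d\nu$ is closed. Its period equals that of the closed form $m\,d\sigma-\nu\,d\varsigma$, which vanishes near $u=0$. Call its primitive $S_0$, with $S_0(t,0,0)=0$. It is holomorphic and $O(\eps^{100})$ for $|t|,|\nu|\le c_*\eps/2$ and $|\mathrm{Im}\,\sigma|\le\frac32\rho_*$.

In terms of $S$, the action has a density which is analytic in $\sigma$, $\nu$, $S_\sigma$, $S_\nu$, and the first derivatives of $S_\sigma,S_\nu$. Let $\cR(S)$ be its Euler--Lagrange expression. It has order four, and order two in $t$. A variation of $S$ moves $x$ along the Hamiltonian vector field whose Hamiltonian is that variation. Hence
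\begin{equation}\label{curl}
d\big(\cM(x)\cdot dx\big)=\pm\cR(S)\,d\sigma\wedge d\nu
\end{equation}
at each fixed time. In particular, $\cR(S_0)=0$.

Suppose that
\begin{equation}\label{vanish}
\nu,\quad S_\sigma,\quad S_\nu,\quad S_{\sigma\sigma},\quad S_{\sigma\nu},\quad S_{\sigma t}
\end{equation}
all vanish at a point. The motion there is a simple shear, and $c=1$. The density is then exactly $\frac12R_0^{-2}(S_{\nu t}^2-S_{\nu\nu}^2)$ plus a constant, where $R_0=R(\sigma,0)$. It follows that
\begin{equation}\label{expand}
R_0^2\big[\cR(S+\varphi)-\cR(S)\big]=\pa_\nu^2\Box\varphi+\sum_{\substack{i+j+k\le4\\k\le2}}\pa_\sigma^i\pa_\nu^j\pa_t^k(a_{ijk}\varphi)+\mathcal N(\varphi).
\end{equation}
Here $\Box=\pa_t^2-\pa_\nu^2$, and $\mathcal N$ is at least quadratic in $\pa^{\le4}\varphi$. The $a_{ijk}$ are analytic in $(\sigma,\nu,\pa^{\le8}S)$, and \emph{those with $j+k=4$ vanish when the quantities \eqref{vanish} do}.

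Fix $s=1+10^{-4}$. For functions holomorphic in $|\mathrm{Im}\,\sigma|<\rho$, define the Gevrey norm
\[
\|f\|_{\rho,\lambda}=\sum_{n\ge0}\frac{\lambda^n}{(n!)^s}\max_{k+l=n}\sup|\pa_t^k\pa_\nu^lf|.
\]
It is submultiplicative. Unless stated otherwise, the supremum in $(t,\nu)$ is over the first of the boxes
\[
Q_h=\{|t|\le2h,\ -2h\le\nu\le12h\},\qquad Q_h'=\{|t|\le h,\ -h\le\nu\le12h\}.
\]
For $h/4\le\lambda'<\lambda\le h$ and $\rho'<\rho$, we have
\begin{equation}\label{loss}
\|\pa_{t,\nu}f\|_{\rho,\lambda'}\lesssim\frac1h\Big(\frac h{\lambda-\lambda'}\Big)^s\|f\|_{\rho,\lambda},\qquad\|\pa_\sigma f\|_{\rho',\lambda}\le\frac{\|f\|_{\rho,\lambda}}{\rho-\rho'}.
\end{equation}
Fix a cutoff $\zeta$, of Gevrey index less than $s$, equal to one on $[-1,1]$ and supported in $(-2,2)$. We call a function \emph{shallow} if it vanishes for $\nu\ge t+10h$.

Given $f$, put $f_\pm(t)=\frac12\zeta(t/h)\big[f(t,0)\pm\int_0^tf_\nu(t',0)\,dt'\big]$, suppressing $\sigma$, and define
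\[
\cH f=f_+(t+\nu)+f_-(t-\nu).
\]
This is a shallow solution of $\Box\cH f=0$. For $|t|\le h$, it has the same Cauchy data on $\nu=0$ as $f$. Thus, by using both an incident and a reflected wave, we can meet both boundary conditions without disturbing the interior.

\begin{lem}\label{solver}
Let $j+k\le4$, $k\le2$, and $h/4\le\lambda\le h$. There is a linear operator $K_{jk}$ on shallow functions such that $\varphi=K_{jk}H$ is shallow and
\[
\pa_\nu^2\Box\varphi=\pa_\nu^j\pa_t^kH\ \text{ in }Q_h',\qquad\varphi=\varphi_\nu=0\ \text{ on }\{\nu=0,\ |t|\le h\}.
\]
Moreover, $\|\varphi\|_{\rho,\lambda}\lesssim h^{4-j-k}\|H\|_{\rho,\lambda}$ if $j+k\le3$, and $\|\varphi\|_{\rho,\lambda}\lesssim h\|H_\nu\|_{\rho,\lambda}$ if $j+k=4$.
\end{lem}

\begin{proof}
For $j+k=4$, take $K_{jk}=K_{j-1,k}\pa_\nu$. Suppose then that $j+k\le3$. Let $I=\int_{12h}^\nu d\nu$. Let $\zeta_h(t,\nu)$ be a cutoff at scale $h$, built from $\zeta$, which equals one on $Q_h'$ and vanishes near $|t|=2h$ and near $\nu=-2h$. Define
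\[
J_\pm H=\int_0^\infty(\zeta_hH)(t-\tau,\nu\mp\tau)\,d\tau .
\]
The operators $I$ and $J_\pm$ preserve shallowness and have norms $O(h)$. In $Q_h'$,
\[
\Box J_\pm H=(\pa_t\mp\pa_\nu)H,\qquad\Box J_+J_-H=H.
\]

It suffices to solve $\Box f=\pa_t^k\pa_\nu^{j-2}H$, with $\pa_\nu^{-1}=I$, and to set $\varphi=f-\cH f$. If $k\le1$, the right-hand side has at most one derivative, so the preceding formulas provide $f$. If $k=2$, then $j\le1$, and we use
\[
\pa_t^2I^{2-j}H=\Box I^{2-j}H+\pa_\nu^jH.
\]
In all cases $\|f\|\lesssim h^{4-j-k}\|H\|$. The same bound holds for $\int_0^tf_\nu\,dt'$. This is immediate for the term $I^{2-j}H$, and for the other terms it follows from $\pa_\nu J_\pm=\pm(\zeta_h-\pa_tJ_\pm)$. Hence it holds for $\cH f$.
\end{proof}

Let $\eps_0$ be a small fixed number and $\rho_*/2\le\rho\le\rho_*$. We say that $S$ is \emph{$(h,\rho,\delta)$-admissible} if $\delta\le h^{30}$ and
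\[
\|\pa^{\le10}S\|_{\rho,h}\le\eps_0,\qquad\big\|S|_{\nu=0}\big\|_{\rho,h}+\big\|S_\nu|_{\nu=0}\big\|_{\rho,h}\le\delta.
\]
Given $h$, we always write
\[
\eta=h^{0.001},\qquad n_*=\lfloor h^{-0.98}\rfloor.
\]

\begin{lem}\label{window}
Let $h$ be small and $S$ be $(h,\rho,\delta)$-admissible. There is a shallow $\varphi$ with $\|\varphi\|_{\rho-2\eta,h/2}\lesssim\delta$ such that $S+\varphi$ has zero Cauchy data on $\{\nu=0,\ |t|\le h\}$, and
\[
\|\cR(S+\varphi)-\cR(S)\|_{\rho-3\eta,h/4}\le2^{-n_*}\quad\text{on }Q_h'.
\]
\end{lem}

\begin{proof}
Write each quantity in \eqref{vanish} as its value on $\nu=0$ plus the integral of its $\nu$-derivative. By admissibility and \eqref{loss}, each has norm $O(h)$ at the radii $(\rho-\eta,3h/4)$. At these radii, therefore, $\|a_{ijk}\|\lesssim1$, and $\|a_{ijk}\|\lesssim h$ if $j+k=4$.

Put $\varphi_0=0$ and
\[
\varphi_{n+1}=-\cH S-\sum K_{jk}\pa_\sigma^i(a_{ijk}\varphi_n)-K_{00}\mathcal N(\varphi_n).
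\]
Then $\|\varphi_1\|_{\rho,h}\lesssim\delta$, and $S+\varphi_n$ has the required Cauchy data for all $n\ge1$. We perform $n_*$ further steps, lowering the radii in equal decrements from $(\rho-\eta,3h/4)$ to $(\rho-2\eta,h/2)$.

Let $\Lambda=n_*^s/\eta$, so that $h\Lambda\le h^{0.01}$. By \eqref{loss}, within one step a $\sigma$-derivative costs $O(\Lambda)$, and a derivative in $t$ or $\nu$ costs $O(\Lambda/h)$. By Lemma \ref{solver}, a term with $j+k\le3$ has operator norm
\[
\lesssim h^{4-j-k}\Lambda^i\le h\Lambda,
\]
since $i\le4-j-k$. A term with $j+k=4$ has norm $\lesssim h\cdot(\Lambda/h)\cdot h=h\Lambda$. On functions of size $O(\delta)$, the last term has Lipschitz constant $\lesssim\delta(\Lambda/h)^8\le h$. By induction, $\|\varphi_{n+1}-\varphi_n\|\lesssim2^{-n}\delta$ at the $n$-th radii.

Take $\varphi=\varphi_{n_*}$. In $Q_h'$ the expression \eqref{expand} equals $\pa_\nu^2\Box(\varphi_{n_*}-\varphi_{n_*+1})$, and the result follows from \eqref{loss}.
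\end{proof}

\section{Correction at the Boundary, II}\label{layer2}

The error in Lemma \ref{window} extends to depth $12h$, beyond the reach of thinner layers. We therefore make it vanish to infinite order at $t=0$. This disturbs the boundary condition again, but only very slightly.

\begin{lem}\label{step}
Let $h$ be small and $S$ be $(h,\rho,\delta)$-admissible. Set
\[
h'=\eta^5h=h^{1.005},\qquad\rho'=\rho-8\eta,\qquad\delta'=\exp\big(-(h')^{-0.97}\big).
\]
There is a function $S'$, defined for $\nu\ge-h$ and equal to $S$ for $|t|\ge h$ or $\nu\ge12h$, with the following properties.
\begin{enumerate}
\item[(i)] $\|\pa^{\le10}(S'-S)\|_{\rho',h'}\le h^{-12}\delta+\delta'$ on $Q_h'$.
\item[(ii)] For $|t|\le h/2$, the Cauchy data of $S'$ on $\nu=0$ have norm at most $\delta'$ at the radii $(\rho',h')$.
\item[(iii)] $\cR(S')-\cR(S)$ vanishes to infinite order at $t=0$.
\end{enumerate}
\end{lem}

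\begin{proof}
Let $\varphi$ be given by Lemma \ref{window}. We seek a formal series $\phi=\cJ^2I^2v$, on $-h\le\nu\le12h$, such that
\begin{equation}\label{formal}
\cR(S+\varphi+\phi)-\cR(S+\varphi)=\cR(S)-\cR(S+\varphi).
\end{equation}
Use case (b) of Section \ref{majorant}, with $\xi=\nu$, $\xi_+=12h$, tangential radius $\rho-4\eta$, and
\[
\lambda=h/8,\qquad\theta=\eta^3h,\qquad d=\eta^3.
\]
By \eqref{theta} and Cauchy's estimates, the Taylor series of a function $f$ satisfies $\|f\|\lesssim\eta^{-2}\|f\|_{\rho-3\eta,h/4}$.

We have $\phi_{tt\nu\nu}=v$. Every other derivative of $\phi$ in \eqref{formal} has order at most four, and order at most two in $t$. It is therefore obtained from $v$ by a nonempty product of the operators $\cJ$, $I$, $\pa_\sigma\cJ$, $\pa_\sigma I$, $\pa_\nu\cJ$. By Lemma \ref{algebra}, each of these has norm $O(\eta^3)$. After multiplication by $R_0^2$, the coefficient of $v$ in the linear part of \eqref{formal} is $1+O(h\eta^{-2})$, and the other coefficients are $O(\eta^{-2})$. Thus \eqref{formal} can be written as a fixed point equation for $v$, with Lipschitz constant $O(\eta)$ on the ball of radius $\eta^3$. It has a solution with $\|\phi\|\lesssim\|v\|\lesssim\eta^{-2}2^{-n_*}$, which vanishes for $\nu\ge11h$.

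The argument of $\Theta$ is at most $13h/d\le\eta$. Use \eqref{theta} and the inequality $(i+n)!\le i!\,n!\,(1-\eta)^{-i}\eta^{-n}$. We find that the coefficients $\phi_k$ are holomorphic for $|\mathrm{Im}\,\sigma|<\rho-7\eta$, with
\[
|\pa_\nu^l\phi_k|\lesssim\eta^{-3}2^{-n_*}\Big(\frac2{\eta^4h}\Big)^{k+l}((k+l)!)^s.
\]
By Borel's theorem in Gevrey classes \cite{Carleson,Dz}, there are smooth functions $e_k$, supported in $[-1,1]$, with $e_k^{(n)}(0)=\delta_{nk}$ and $|e_k^{(n)}|\le C^{k+n+1}(n!/k!)^s$. We realize the formal series by the function
\[
\phi=\sum_k\phi_k\,\vartheta^ke_k(t/\vartheta),
\]
where $\vartheta$ is a small fixed multiple of $\eta^4h$. Its Gevrey radius is comparable to $\eta^4h$, so that
\[
\|\pa^{\le10}\phi\|_{\rho',h'}\le h^{-12}2^{-n_*}\le\delta'/2.
\]
The function $S'=S+\zeta(2t/h)\varphi+\phi$ has all the stated properties.
\end{proof}

We can now assemble the approximate solution. Let $X_0\in\Sigma$ be the material point corresponding to $P$.

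\begin{lem}\label{approx}
For small $\eps$ and $t_1=t_1(\eps)$, there is a smooth pair $(\bar x,\bar p)$ on $(0,t_1]\times\overline\Sigma$ with the following properties. Each $\bar x(t,\cdot)$ is a diffeomorphism which preserves $dX$ and fixes $\pa\Sigma$ pointwise. The pair agrees with the wave of Lemma \ref{core} outside an $O(\eps^2)$-neighborhood of $\pa\Sigma$, and it is smooth up to $t=0$ away from $X_0$. The error $\bar f=\cM(\bar x)+\nabla_{\bar x}\bar p$ satisfies
\begin{equation}\label{error}
|\pa^\alpha\bar f|\le C_\alpha\exp(-t^{-0.9})\quad\text{for all }\alpha.
\end{equation}
Finally, $\|\pa_{t,X}(\bar x-X)\|_{L^2}\to0$ as $\eps\to0$, uniformly in $t$.
\end{lem}

\begin{proof}
The function $S_0$ is $(h_0,\rho_*,\delta_0)$-admissible for $h_0=\eps^2$ and $\delta_0=h_0^{30}$, and $\|\pa^{\le10}S_0\|_{\rho_*,h_0}\le h_0$. Apply Lemma \ref{step} repeatedly, obtaining $S_j,h_j,\rho_j,\delta_j$. This is legitimate because $Q_{h_{j+1}}\subset Q'_{h_j}$, and because $\sum h_j^{0.001}$ and $\sum h_j^{-12}\delta_j$ tend to zero with $\eps$. The $S_j$ converge in $C^\infty(\{\nu\ge0\})$ to a limit $S_\infty$.

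Consider $E_j=\cR(S_{j+1})-\cR(S_j)$, which vanishes for $t\ge h_j$. By (i), $|\pa^\alpha E_j|\lesssim h_j^{-C_\alpha}\delta_j$. For $j\ge1$ and $h_j^{1.01}\le t\le h_j$, this is $O(\exp(-t^{-0.95}))$. For $t\le h_j^{1.01}$ we use (iii). Taylor's formula, at the optimal order for the Gevrey bound, gives
\[
|\pa^\alpha E_j|\lesssim h_j^{-C_\alpha}\exp\big(-C^{-1}(h_{j+1}/t)^{1/(s-1)}\big).
\]
Here $h_{j+1}/t\ge t^{-0.004}$, so the same bound holds. At a given time only $O(|\log t|)$ of the $E_j$ are nonzero. Hence $\cR(S_\infty)=\sum E_j$ obeys \eqref{error}.

The Cauchy data of $S_\infty$ on $\nu=0$ obey \eqref{error} as well. Indeed, for $2h_{j+1}\le t\le2h_j$ they coincide with those of $S_{j+1}$, whose derivatives are $O(h_j^{-C_\alpha}\delta_j)$. Define $\bar x$ near the boundary by \eqref{gen}, with
\[
\bar S=S_\infty-\zeta(\nu/h_0)\big(S_\infty|_{\nu=0}+\nu\,\pa_\nu S_\infty|_{\nu=0}\big).
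\]
Then $\bar x$ is a measure-preserving local diffeomorphism which fixes the boundary, so it is a diffeomorphism by degree theory. Also $\cR(\bar S)$ obeys \eqref{error}.

Continue the pressure from $\nu=12h_0$ to the boundary so that the form $\cM(\bar x)\cdot d\bar x+d\bar p$ has no $d\nu$-component. By \eqref{curl}, its $d\sigma$-component is an integral of $\cR(\bar S)$. This proves \eqref{error}.

For the last assertion, \eqref{ansatz} and Lemma \ref{core}(iii) give
\[
|\pa_{t,X}(x-X)|\lesssim\eps^{100}(1+\psi^{-1})
\]
for the wave, while $dX=\psi^2d\sigma\,du$. The boundary corrections tend to zero in $C^1$.
\end{proof}

From now on $\eps$ is fixed, and constants may depend on it. By \eqref{ansatz} and Lemma \ref{core}(ii), in the material variables we have
\begin{equation}\label{rates}
\|\bar x_t\|_{L^\infty}\sim\|\nabla\bar x\|_{L^\infty}\sim t^{-1},\qquad|\pa^\alpha(\bar x,\bar p)|\lesssim t^{-C_\alpha}.
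\end{equation}

\section{Weighted $L^2$ Estimate}\label{weight}

In this section and the next, $(x,p)$ is a smooth, incompressible, clamped motion on an interval $(0,t_*)\subset(0,t_1]$. It agrees with $(\bar x,\bar p)$ for $t$ near $0$, and it solves
\begin{equation}\label{forced}
\cM(x)+\nabla_xp=\bar f+f,
\end{equation}
where $f$ obeys \eqref{error}. Put
\[
y=x-\bar x,\qquad Y_k(t)=\sum_{j\le k}\|\pa_t^jy(t)\|_{H^{k-j}},\qquad\fw(t)=\exp(-t^{-4/5}).
\]
We make the bootstrap assumption
\begin{equation}\label{boot}
Y_{20}\le\fw\quad\text{on }(0,t_*).
\end{equation}
Constants may depend on those in \eqref{error}, but not otherwise on $x$, $f$, or $t_*$.

\begin{lem}\label{low}
Under these assumptions, $\|y(t)\|_{L^2}\lesssim\fw(t)^{5/4}$.
\end{lem}

\begin{proof}
In this proof all coefficients are evaluated on $\bar x$, and we drop the bars on it. Normalize $p-\bar p$ to have mean zero. By the equation, it is $O(t^{-C}\fw)$ in $C^1$. Linearization gives
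\begin{equation}\label{lin}
y_{tt}-\Delta_cy+\cB y+\nabla_x(p-\bar p)=O(t^{-C}\fw^2),\qquad\dv_xy=O(t^{-C}\fw^2),
\end{equation}
where the second bound also holds for first derivatives, and
\begin{multline*}
\cB y=-R^{-1}\nabla\cdot\big(R(c^2)_r\,y^r\nabla x\big)-(\nabla_xy)^\top\nabla_x\bar p\\
+\big[(c^2)_r\nabla x:\nabla y+\big(\tfrac12(c^2)_{rr}|\nabla x|^2+\Pi_{rr}\big)y^r\big]e_r.
\end{multline*}

\subsection*{The multiplier.}
Let $V$ be a vector field in space-time with $Vt=1$. In Eulerian coordinates $V=\pa_t+w\cdot\nabla_x$, where $w=Vx$. Set
\[
My=Vy+Ay,\qquad Ay=(\dv_xw)\,y-y\cdot\nabla_xw.
\]
The flux form of $My$, relative to $r\,dr\wedge dz$, is the Lie derivative along $V$ of the flux form of $y$. Hence
\begin{equation}\label{divM}
\dv_x(My)=(V+\dv_xw)\dv_xy.
\end{equation}

Near $P$ we work in the coordinates $(t,\sigma,u)$. Write $L/L^t=\pa_t+\ell\pa_\sigma=\hat L$, and choose
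\[
V=\hat L+\gamma\pa_u,\qquad\gamma=\frac{\beta}{\psi b},\qquad\beta=b(P)-\int_{-\eps}^ub\,\hat L\psi\,du.
\]
In a small neighborhood of $P$ we have $\gamma\sim\psi^{-1}$. Using a fixed cutoff, we join this field by convex combination to the material derivative $\pa_t$, which is used outside that neighborhood. Away from $P$ all coefficients are bounded, so it suffices to estimate them near $P$. There, since $\psi-\psi_0$ is $t$ times a smooth function,
\begin{equation}\label{psider}
t\lesssim\psi,\qquad|\psi_\sigma|+|\psi_u|\lesssim\psi^{3/4},\qquad|\psi_{\sigma u}|+|\psi_{uu}|\lesssim\psi^{1/2}.
\end{equation}
Recall also that $\pa_uL^a$, and hence $\ell_u$, is a smooth multiple of $\psi$.

By \eqref{ansatz}, $w=\hat Lx+\beta x_\sigma+\psi\beta N/b$ is smooth. Moreover, $\pa_u\hat Lx$ equals $b(\hat L\psi)x_\sigma$ plus a smooth multiple of $\psi$. The function $\beta$ was chosen to cancel the first of these terms. Thus $w_u$ is a linear combination of $\psi,\psi_\sigma,\psi_u$ with smooth coefficients, and by \eqref{frame} so is $\psi^2A$. From \eqref{psider} we get
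\begin{equation}\label{Abounds}
\begin{gathered}
|A|\lesssim\psi^{-5/4},\qquad|A_u|\lesssim\psi^{-3/2},\qquad|DA|\lesssim\psi^{-9/4},\\
|\gamma_u|\lesssim\psi^{-5/4},\qquad|D\gamma|\lesssim\psi^{-2}.
\end{gathered}
\end{equation}

Define $\se^2=|Dy|^2+\psi^{-3}|y_u|^2$ near $P$, and $\se=|\pa_{t,X}y|$ elsewhere. Near $P$,
\begin{equation}\label{ebounds}
|\pa_{t,X}y|\lesssim\psi^{-1/2}\se,\qquad|\nabla_xy|\lesssim\psi^{-1}\se,\qquad|My|\lesssim\se+\psi^{-5/4}|y|.
\end{equation}
We shall call a term \emph{acceptable} if it is bounded by $Ct^{-7/4}(\se^2+t^{-7/2}|y|^2)$.

\subsection*{The wave operator.}
Write \eqref{box} as $\pa_\alpha(\mathcal G^{\alpha\alpha'}y_{\alpha'})$, where $\mathcal G^{aa'}=\mu G^{aa'}$, $\mathcal G^{au}=L^a$, and $\mathcal G^{uu}=0$. Then
\begin{equation}\label{ident}
\pa_\alpha(\mathcal G^{\alpha\alpha'}y_{\alpha'})\cdot Vy=\pa_\alpha\mathcal P^\alpha-\mathcal G^{\alpha\alpha'}(\pa_\alpha V^{\alpha''})\,y_{\alpha''}\cdot y_{\alpha'}+\tfrac12\pa_{\alpha''}(V^{\alpha''}\mathcal G^{\alpha\alpha'})\,y_\alpha\cdot y_{\alpha'},
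\end{equation}
with $\mathcal P^\alpha=\mathcal G^{\alpha\alpha'}y_{\alpha'}\cdot Vy-\frac12V^\alpha\mathcal G(dy,dy)$. In particular,
\[
\mathcal P^t=\gamma L^t|y_u|^2+\mu\gamma\,y_t\cdot y_u+\mu\big(\tfrac12|y_t|^2+\ell\,y_t\cdot y_\sigma+\tfrac12c^2g^{\sigma\sigma}|y_\sigma|^2\big).
\]
By \eqref{eik} and the Cauchy--Schwarz inequality, $\ell^2<c^2g^{\sigma\sigma}$. The second term is $O(\psi^{1/2}\mu\se^2)$. Therefore $\mathcal P^t\sim\mu\se^2$ near $P$. The energy density is linear in $V$, so it remains positive in the transition region.

Since $dX=\mu\,d\sigma\,du$, we divide the last two terms of \eqref{ident} by $\mu=\psi^2$. By \eqref{psider}, \eqref{Abounds}, and $|\ell_u|\lesssim\psi$, the result is bounded by
\[
\psi^{-2}\big(\psi^{3/4}|Dy|^2+\psi^{-5/4}|Dy||y_u|+\psi^{-2}|y_u|^2\big)\lesssim\psi^{-7/4}\se^2.
\]
The multiplier $Ay$ produces a divergence and the term $\mu^{-1}\mathcal G(dy,d(Ay))$. Now
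\[
\mathcal G(dy,d(Ay))=\mu G^{aa'}y_a\cdot(Ay)_{a'}+Ly\cdot(Ay)_u+y_u\cdot L(Ay).
\]
By \eqref{Abounds}, this term is $O(\psi^{-7/4}\se^2+\psi^{-7/2}\se|y|)$. All of these terms are acceptable.

\subsection*{The lower order terms.}
Near $P$ we have $|\nabla x|\lesssim\psi^{-1}$ and $|\nabla^2x|\lesssim\psi^{-13/4}$. So the terms of $\cB y$ without pressure are $O(\psi^{-3/2}\se+\psi^{-13/4}|y|)$.

Let $x_\sigma^*,N^*$ be the basis dual to $x_\sigma,N$. By \eqref{frame} and Lemma \ref{core}(ii),
\[
\nabla_x\bar p=O(\psi^{-7/4})N^*+O(1).
\]
The large part meets only the derivatives $N^*\cdot y_\sigma$ and
\[
N^*\cdot(N\cdot\nabla_x)y=\dv_xy-y^r/r-x_\sigma^*\cdot y_\sigma.
\]
By \eqref{lin}, both are $O(\se+|y|+t^{-C}\fw^2)$. Hence
\[
|\cB y|\lesssim t^{-7/4}\se+t^{-13/4}|y|+t^{-C}\fw^2,
\]
and $\cB y\cdot My$ is acceptable up to $O(t^{-C}\fw^3)$.

\subsection*{Conclusion.}
Let $\cE_V(t)\sim\int\se^2dX$ be the energy associated with $V$. With $y_t$ again denoting the material derivative, put
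\[
\cE=\cE_V+\int\big(y_t\cdot Ay+Bt^{-7/2}|y|^2\big)dX.
\]
Since $|y_t\cdot Ay|\lesssim t^{-7/4}\se|y|$, we have $\cE\sim\int(\se^2+t^{-7/2}|y|^2)\,dX$ for a large constant $B$. The divergence of $V$ with respect to $dX\,dt$ is $\dv_xw=O(t^{-5/4})$. Thus
\[
\frac d{dt}\int|y|^2dX\lesssim\int\big(\se|y|+t^{-5/4}|y|^2\big)dX,
\]
which is acceptable after multiplication by $t^{-7/2}$. The derivative of $t^{-7/2}$ has a favorable sign.

Now pair \eqref{lin} with $My$. There are no boundary terms, because $y=0$ and $V=\pa_t$ on $\pa\Sigma$. By \eqref{divM}, the pressure contributes $O(t^{-C}\fw^3)$. We obtain
\[
\cE'\le Ct^{-7/4}\cE+Ct^{-C}\fw^3.
\]
Since $\cE$ vanishes near $t=0$ and $3/4<4/5$,
\[
\cE(t)\lesssim\int_0^t\exp(C\tau^{-3/4})\,\tau^{-C}\fw(\tau)^3d\tau\lesssim\fw(t)^{5/2}.\qedhere
\]
\end{proof}

\section{Higher Order Energy Estimates}\label{higher}

For higher derivatives the standard energy suffices. The wave speed depends on $x$ and not on $\nabla x$, so its Lipschitz norm is only $O(1/t)$, while the pressure is of lower order in the interior. Put $Z_k=Y_k+\fw^2$.

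\begin{lem}\label{high}
Assume \eqref{boot}. If $k\ge19$ and $Y_k\lesssim1$, then
\[
Y_{k+1}(t)\lesssim\sup_{\tau\le t}\tau^{-C}Z_k(\tau),
\]
with constants depending on $k$.
\end{lem}

\begin{proof}
In this proof $\Delta_c$, $\nabla_x$, and $\dv_x$ refer to the exact motion $x$. Let $q=p-\bar p-y\cdot\nabla_{\bar x}\bar p$, normalized to have mean zero. We have the exact identity $(\nabla_x-\nabla_{\bar x})\bar p=-(\nabla_xy)^\top\nabla_{\bar x}\bar p$. Subtracting the equations for $x$ and $\bar x$, and the constraints $\dv_xx_t=0$ and $\dv_{\bar x}\bar x_t=0$, we get
\begin{equation}\label{diff}
y_{tt}-\Delta_cy+\nabla_xq=B_1\nabla y+B_0y+f,\qquad\dv_xy_t=B_1'\nabla y+B_0'y.
\end{equation}
The coefficients are smooth functions of $(t,X,y,\nabla y)$. By \eqref{rates}, $|B_1|\lesssim t^{-1}$, and all coefficients and their derivatives are $O(t^{-C})$. They are $O(1)$ in a fixed collar $\Sigma_0$ of $\pa\Sigma$, and in a slightly larger collar.

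The first equation expresses $\nabla q$ through $f$ and two derivatives of $y$. When \eqref{diff} is differentiated, all factors in a product except the highest are bounded, by Sobolev's inequality. We say that a term has \emph{order $j$} if it is linear in derivatives of $y$ of order at most $j$, or in derivatives of $f$, with coefficients as above. Its $L^2$ norm is then $O(t^{-C}Z_j)$. Put
\[
E=\int\big(|\pa_t^{k+1}y|^2+c^2|\nabla\pa_t^ky|^2\big)dX,\qquad Z=(Z_kZ_{k+1})^{1/2}.
\]

\subsection*{Elliptic estimates.}
Let $(v,\pi)$ be obtained from $(y,q)$ by applying $k-1$ vector fields, each of which is $\pa_t$ or a fixed smooth field tangent to $\pa\Sigma$. Then $v=0$ on $\pa\Sigma$, and
\begin{equation}\label{stokes}
v_{tt}-\Delta_cv+\nabla_x\pi=(\text{order }k),\qquad\dv_xv=(\text{order }k-1).
\end{equation}
The $H^2\times H^1$ estimate for this Stokes system follows from the energy estimate by difference quotients. Its constant is therefore polynomial in the bounds for the coefficients, and
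\[
\|v\|_{H^2}+\|\nabla\pi\|_{L^2}\lesssim t^{-C}\big(\|v_{tt}\|_{L^2}+Z_k\big).
\]
Use induction on the number of spatial fields, and recover the remaining normal derivatives in $\Sigma_0$ from the equations. This gives
\begin{equation}\label{ell}
Z_{k+1}\lesssim t^{-C}\big(E^{1/2}+Z_k\big).
\end{equation}

From now on $v=\pa_t^{k-1}y$ and $\pi=\pa_t^{k-1}q$. By \eqref{diff},
\begin{equation}\label{Hdef}
H:=\dv_xv_{tt}=B_2\nabla\pa_t^ky+(\text{order }k),
\end{equation}
where $B_2$ is bounded in $\Sigma_0$. We claim that
\begin{equation}\label{press}
\begin{gathered}
\|\pi\|_{L^2}+\|\nabla\pi\|_{L^2(\Sigma\setminus\Sigma_0)}\lesssim t^{-C}Z,\\
\|\nabla\pi\|_{L^2(\Sigma_0)}\lesssim E^{1/2}+t^{-C}Z.
\end{gathered}
\end{equation}

To see this, pair \eqref{stokes} with a gradient $\nabla_x\phi$. By \eqref{Hdef} and two integrations by parts, the term $v_{tt}$ contributes $O(t^{-C}Z_k\|\phi\|_{H^1})$. First let $\phi$ solve the Neumann problem $\dv_x\nabla_x\phi=\pi$. In Eulerian variables this is a fixed elliptic problem, so $\|\phi\|_{H^2}\lesssim t^{-C}\|\pi\|_{L^2}$. The term $\Delta_cv$ contributes at most
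\[
Ct^{-C}\big(\|\nabla v\|_{L^2(\Sigma)}+\|\nabla v\|_{L^2(\pa\Sigma)}\big)\|\phi\|_{H^2}\lesssim t^{-C}Z\|\phi\|_{H^2},
\]
by the trace inequality. This bounds $\|\pi\|_{L^2}$.

Next take $\phi=\zeta_0^2\pi$, with $\zeta_0$ an interior cutoff. By the second equation of \eqref{stokes}, $\dv_x\Delta_cv$ is a sum of terms of order $k$ and first spatial derivatives of such terms. So $\Delta_cv$ now contributes $O(t^{-C}Z_k\|\phi\|_{H^1})$, and the interior bound follows. The bound in $\Sigma_0$ is the Stokes estimate, localized to the larger collar where the coefficients are bounded. This proves \eqref{press}.

\subsection*{The energy inequality.}
Apply $\pa_t^k$ to the first equation of \eqref{diff}, and pair with $\pa_t^{k+1}y$. We have $|\pa_t(c^2)|+|B_1|\lesssim t^{-1}$. The terms in which all $k$ derivatives fall on a coefficient contain $\nabla\pa_t^ky$ with an additional factor $O(t^{-C}\fw)$, or have order $k$. Hence, apart from the three terms below, everything is bounded by
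\begin{equation}\label{rhs}
Ct^{-1}E+Ct^{-C}ZZ_{k+1}.
\end{equation}

The first remaining term is $k\int\pa_t(c^2)\nabla\pa_t^{k-1}y:\nabla\pa_t^{k+1}y\,dX$. Integration by parts in $t$ turns it into the derivative of a quantity of size $t^{-C}Z_kZ_{k+1}$, plus terms bounded by \eqref{rhs}.

The second is the commutator term $k\int\big(\pa_t(\nabla x)^{-\top}\big)\nabla\pi\cdot\pa_t^{k+1}y\,dX$. Its coefficient is bounded in $\Sigma_0$, so \eqref{press} bounds it by \eqref{rhs}.

The third is
\[
\int\nabla_x\pi_t\cdot\pa_t^{k+1}y\,dX=-\frac d{dt}\int\pi H\,dX+\int\pi H_t\,dX.
\]
Here $H_t=B_2\nabla\pa_t^{k+1}y+(\text{order }k+1)$. After an integration by parts in space, \eqref{press} bounds the last integral by \eqref{rhs}.

We have shown that $(E+\widetilde E)'$ is bounded by \eqref{rhs}, where $|\widetilde E|\lesssim t^{-C}ZZ_{k+1}$. By \eqref{ell} and Young's inequality, for any given $C$,
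\[
Ct^{-C}ZZ_{k+1}\le\tfrac14E+C't^{-C'}Z_k^2.
\]
Both $E$ and $\widetilde E$ vanish near $t=0$. Gronwall's inequality gives $E(t)\lesssim\sup_{\tau\le t}\tau^{-C}Z_k(\tau)^2$, and \eqref{ell} completes the proof.
\end{proof}

\section{Proof of the Main Theorem}\label{proof}

For large $n$, let $(x_n,p_n)$ solve the clamped incompressible problem
\[
\cM(x_n)+\nabla_{x_n}p_n=\zeta(nt)\bar f,\qquad(x_n,p_n)=(\bar x,\bar p)\quad\text{for }t\le1/n.
\]
By Lemma \ref{local}, it exists past $t=1/n$. This is \eqref{forced} with $f=(\zeta(nt)-1)\bar f$. Derivatives of the cutoff cost only powers of $1/t$, and the proof of Lemma \ref{approx} gave an exponent larger than $0.9$. Hence $f$ obeys \eqref{error} uniformly in $n$.

Suppose that \eqref{boot} holds for $y=x_n-\bar x$. By Lemma \ref{low}, $Y_0\lesssim\fw^{5/4}$. Interpolate between $Y_0$ and $Y_{20}$, in space and in time, on $[t/2,t]\times\Sigma$. Since $\fw$ is increasing, we get
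\[
Y_{19}\lesssim t^{-C}\fw^{1+\theta_0}
\]
for some fixed $\theta_0\in(0,1/4)$. Lemma \ref{high} then gives $Y_{20}\lesssim t^{-C}\fw^{1+\theta_0}$. This is at most $\fw/2$ if $t_1$ is small, independently of $n$. By continuity, \eqref{boot} holds as long as the solution exists in $(0,t_1]$.

By induction on $k$, Lemma \ref{high} now yields
\begin{equation}\label{all}
Y_k\le C_kt^{-C_k}\fw\quad\text{for every }k,
\end{equation}
uniformly in $n$. The equation gives the same bounds for $p_n-\bar p$, normalized to have mean zero. Thus the solution is smooth up to the end of its interval of existence, and by Lemma \ref{local} it exists on all of $(0,t_1]$.

By the Arzel\`a--Ascoli theorem, a subsequence converges in $C^\infty$ on compact time intervals. The limit $(x,p)$ is clamped and solves \eqref{axi} with no force. By \eqref{all}, it differs from $(\bar x,\bar p)$ by a smooth function which vanishes to infinite order at $t=0$. Each $x(t,\cdot)$ is a diffeomorphism, as in Lemma \ref{approx}.

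The rates of blow-up follow from \eqref{rates}. The $L^2$ bound follows from Lemma \ref{approx}, if first $\eps$ and then $t_1$ are small. At $t=0$, the map $(\sigma,u)\mapsto(\sigma,m)$ is a homeomorphism which is regular except at $P$. Hence $(x,p)$ is continuous up to $t=0$, and smooth there away from $X_0$. Rotate about the axis, let $\Gamma$ be the circle through $X_0$, and replace $t$ by $T-t$ with $T=t_1$. This proves Theorem \ref{thm}. \qed

\begin{rem}
The hypothesis $c_2>0$ was used only to ensure that $\kappa\ne0$ in \eqref{Lpsi}. For the Hookean material $\psi$ satisfies a homogeneous linear equation, so it cannot reach zero, and a singularity would require a different mechanism.
\end{rem}

\end{document}
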